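\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\bf E}}
\newcommand{\pr}{{\bf P}}
\newcommand{\G}{{\cal G}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\K}{{\cal K}}
\newcommand{\C}{{\cal C}}
\newcommand{\LL}{{\cal L}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }

\title{On the threshold for $3$-regular subgraphs\\ of\\ random graphs.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a constant $\rho$ such that the random graph $\G(n,c/n)$ asymptotically almost surely has a $3$-regular subgraph if $c>\rho$, and has none if $c<\rho$. This constant is not the threshold for the $3$-core. We identify it as the point at which the Poisson branching tree first has an invariant random $3$-regular subgraph that passes every local first moment test. The main step is to prove that a large subgraph which is $3$-regular apart from $o(n)$ vertices can be traded for one which is exactly $3$-regular, at the price of an arbitrarily small increase in $c$.
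\end{abstract}

\section{Introduction}

This paper concerns the point at which the random graph $\G(n,p)$ acquires a nonempty $3$-regular subgraph. Any $k$-regular subgraph lies in the {\sl $k$-core}, the graph left when vertices of degree less than $k$ are deleted for as long as possible. Pittel, Spencer and Wormald~\cite{PSW} showed that for $k\ge3$ the $k$-core becomes nonempty at $p=c_k/n$, where
\[
c_k=\min_{x>0}\frac{x}{\pr({\rm Po}(x)\ge k-1)}.
\]
In particular $c_3\approx3.351$ and $c_4\approx5.149$. We say that an event holds a.a.s.\ if its probability tends to one as $n\to\infty$.

Bollob\'as, Kim and Verstra\"ete~\cite{BKV} conjectured that $k$-regular subgraphs also have a sharp threshold, and showed that they are present once $pn$ exceeds about $4k$. For large $k$, Pra{\l}at, Verstra\"ete and Wormald~\cite{PVW} lowered this bound to $c_{k+2}$. It was reduced to $c_{k+1}$ by Chan and Molloy~\cite{CM}, and to $c_k+e^{-k/300}$ by Mitsche, Molloy and Pra{\l}at~\cite{MMP}. Using Friedgut's theorem~\cite{F}, Letzter~\cite{L} proved that for each $k\ge 3$ there is a sharp threshold $\rho_k(n)/n$. That argument does not say what $\rho_k(n)$ is, or whether it converges.

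The bounds of~\cite{PVW,CM,MMP} come from applying Tutte's factor theorem inside a core, and place the threshold near that of a core. For $k=3$ the thresholds for the $k$-core and for a $k$-regular subgraph differ. It is known from~\cite{BKV} that
\begin{equation}\label{known}
c_3<\liminf\rho_3(n)\le\limsup\rho_3(n)\le c_4 .
\end{equation}
Pretti and Weigt~\cite{PW} predicted by the cavity method that $k=3$ is the only value for which they differ, and gave the estimate $3.3546$. The usual tool for proving that such a quantity converges is interpolation~\cite{BGT}, but it needs a convexity property which is not known for this problem.

In this paper we prove that the limit exists, and characterise it. Let $\T_c$ be the branching tree with ${\rm Po}(c)$ offspring. An invariant random subgraph of $\T_c$ is {\it admissible} if nothing that can be computed from it by a local rule is excluded by the first moment method. The precise definition, which is a family of entropy inequalities not involving $n$, is in Section~\ref{sec:ent}.

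\begin{theorem}\label{main}
Let $\rho$ be the infimum of those $c$ for which $\T_c$ has an admissible $3$-regular subgraph. Then $\G(n,c/n)$ a.a.s.\ has a $3$-regular subgraph if $c>\rho$, and a.a.s.\ has none if $c<\rho$.
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{sec:main}. By~\eqref{known} we have $c_3<\rho\le c_4$.

Entropy arguments are blind to $o(n)$ vertices, so they can only produce subgraphs that are nearly regular. The {\it deficiency} of a graph $F$ with all degrees in $\{1,2,3\}$ is $3|V(F)|-2|E(F)|$. A small deficiency is not easy to repair. Deleting a vertex of degree two creates two more, and adding a few random edges does not stop this process. Our main task is to prove the following.

\begin{theorem}\label{repair}
Let $c_0\ge c_3$ and $\alpha>0$. Suppose that for every $x>0$, the graph $\G(n,c_0/n)$ a.a.s.\ has a subgraph of maximum degree at most three, with at least $\alpha n$ edges and deficiency at most $xn$. Then $\G(n,c/n)$ a.a.s.\ has a $3$-regular subgraph for every $c>c_0$.
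\end{theorem}

The proof, in Section~\ref{sec:repair}, does not try to mend a given subgraph. It studies the vertices at which one extra half-edge would be worth more than many random edges. We show that such a vertex almost always owes this property to a neighbour, and that the property is passed on at the subcritical rate of the deletion process for the $3$-core. So these vertices are too rare to account for a small deficiency that persists.

The nearly regular subgraphs are supplied by the next lemma, which we use as a tool and prove in Section~\ref{sec:lem}. Its terms are defined in Section~\ref{sec:ent}.

\begin{lemma}\label{realise}
Let $Y$ be an admissible labelled tree of bounded degree. Let $G_n$ be the configuration multigraph on a bounded degree sequence whose empirical law tends to the law of the root degree of $Y$. Then for every $r$ and $\eps>0$, a.a.s.\ $G_n$ has a labelling for which the empirical law of the balls of radius $r$ is within $\eps$ of their law in $Y$, in total variation.
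\end{lemma}

The entropy in the definition of admissibility is due to Bowen~\cite{Bo} and to Bordenave and Caputo~\cite{BC}. Backhausz and Szegedy~\cite{BS} showed that such inequalities are necessary for a labelling to exist, and a sufficient condition based on the second moment was given in~\cite{BBS}. We also use the planting method~\cite{AC}, the pinning lemma~\cite{Mo,CKPZ}, the monotonicity of the Bethe potential familiar from coding theory~\cite{KYMP}, and an elementary form of the container method~\cite{BMS,ST}.

We do not compute $\rho$. Two questions remain: (1) whether $\rho$ has the value predicted in~\cite{PW}, and (2) how wide the window is in which the first $3$-regular subgraph appears.

Throughout, logarithms are natural, $H$ denotes entropy and $I$ denotes mutual information. Multigraphs may have loops, and we omit rounding where it does not matter.

\section{Entropy of Labelled Trees}\label{sec:ent}

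Here and in Section~\ref{sec:lem}, the half-edges at each vertex are numbered. We write $v(h)$ for the vertex of a half-edge $h$, and $\bar h$ for the other half of its edge. Balls in a multigraph are taken in the universal cover.

A {\it labelled tree} is a random tree of bounded degree with root $o$, whose vertices carry symbols from a finite set, and which is {\it invariant}. This means that
\[
\E\sum_{g\ni o}\phi(g)=\E\sum_{g\ni o}\phi(\bar g)
\]
for every nonnegative function $\phi$ of the tree as seen from a half-edge. Let $\bar d=\E\deg o>0$. We let $h$ denote the random half-edge for which $\E\phi(h)$ is this expectation divided by $\bar d$. In a finite graph we take $o$ and $h$ uniformly at random, and call the resulting laws {\it empirical}.

A {\it decoration} $\xi$ gives a symbol from a finite set to each vertex and each half-edge. The {\it type} of $h$ is $x(h)=(\xi(h),\xi(\bar h))$. The type $X(v)$ of a vertex consists of $\xi(v)$ and the list of the types of its half-edges. Put
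\[
\Sigma(\xi)=H(X(o)\mid\deg o)-\frac{\bar d}{2}H(x(h)).
\]
Mark each edge independently with probability $t$. A decoration is {\it local} if each of its symbols is a function of the labelled and marked ball of some fixed radius around that position. The labelled tree is {\it admissible} if $\Sigma(\xi)\ge0$ for every $t\in[0,1]$ and every local decoration $\xi$.

Number the half-edges at each vertex of $\T_c$ in random order. We describe a subgraph by labelling each vertex with the set of its half-edges that are used. To {\it truncate} a graph at $\Delta$, delete every edge having an end of degree more than $\Delta$. An {\it admissible $3$-regular subgraph} of $\T_c$ is an invariant random subgraph with all degrees in $\{0,3\}$, such that the root has degree three with positive probability, and such that truncating $\T_c$ at any $\Delta\ge1$ leaves an admissible labelled tree.

\begin{lemma}\label{first}
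Let $G_n$ be a configuration multigraph with $n$ vertices, bounded degrees and $M=\Theta(n)$ edges. For any fixed set of symbols and any $\gamma>0$, a.a.s.\ every decoration of $G_n$ has empirical value $\Sigma(\xi)\ge-\gamma$.
\end{lemma}

\begin{proof}
There are polynomially many empirical laws for $X(o)$. Fix one. It can be realised by $\exp(nH(X(o)\mid\deg o)+O(\log n))$ assignments of types to the vertices. Call a pairing of the half-edges {\it compatible} with an assignment if paired half-edges have mutually reversed types. Such pairings exist only if the assignment is {\it balanced}: each type of half-edge occurs as often as its reverse, and an even number of times if it is its own reverse. In that case, by Stirling's formula, they form a fraction $\exp(-MH(x(h))+O(\log n))$ of all pairings. So the expected number of decorations with this law is $\exp(n\Sigma+O(\log n))$. Now use Markov's inequality.
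\end{proof}

The rest of this section is needed only in Section~\ref{sec:lem}. Consider a labelled tree with vertex labels $\kappa(v)$ that determine the degrees, and with additional labels $\mu(h)$ from a finite set on the half-edges, the whole being invariant. A {\it field} $a$ is a measurable function of this tree as seen from a half-edge. We abbreviate $a(h)$ to $a$ and $a(\bar h)$ to $\bar a$, and write $b\le a$ if $b$ is a function of $a$.

Let $\partial a(h)$ consist of $\kappa(v(h))$, the number of $h$, and the values $a(\bar g)$ for the other half-edges $g$ at $v(h)$. Call $a$ {\it closed} if $\partial a\le a$. Put $a_i=(a,\partial a,\dots,\partial^ia)$, and let $[a]$ be the closed field $(a,\partial a,\partial^2a,\dots)$.

Let $S(a)$ be the relative entropy of the law of $(\kappa(o),(a(\bar g))_{g\ni o})$, with respect to the law in which the entries $a(\bar g)$ are replaced by independent copies of $a$. Define
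\[
\Phi(a)=S(a)-\frac{\bar d}{2}I(a;\bar a).
\]
If $a$ takes finitely many values, then $S(a)=\bar dH(a)-H((a(\bar g))_{g\ni o}\mid\kappa(o))$, and we put
\[
\Sigma'(a)=H\big((a(g),a(\bar g))_{g\ni o}\mid\kappa(o)\big)-\frac{\bar d}{2}H(a,\bar a).
\]

\begin{lemma}\label{descent}
Suppose that $\Sigma'(a)\ge-\omega$ for every field $a$ that takes finitely many values and depends on a ball of bounded radius. If $I([\mu];\overline{[\mu]})<\infty$, then $\Phi([\mu])\le\omega$.
\end{lemma}

\begin{proof}
Let $b\le a\le[\mu]$, with $a$ closed. Reveal the entries $a(\bar g)$ one at a time, given $\kappa(o)$ and all the $b(\bar g)$. The chain rule and the convexity of relative entropy give
\[
0\le S(a)-S(b)\le\bar d\,I(a;\overline{\partial a}\mid b).
\]
In particular $S(a)$ is finite. We also have
\begin{align*}
I(a;\bar a)-I(b;\bar b)&=2I(a;\bar b\mid b)+I(a;\bar a\mid b,\bar b),\\
I(a;\overline{\partial a}\mid b)\le I(a;\bar a\mid b)&=I(a;\bar b\mid b)+I(a;\bar a\mid b,\bar b).
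\end{align*}
Taking first $b=\partial a$ and then a general $b$, we obtain
\begin{equation}\label{mono}
\Phi(\partial a)\ge\Phi(a),\qquad \Phi(b)\ge\Phi(a)-\frac{\bar d}{2}I(a;\bar a\mid b,\bar b).
\end{equation}

By approximation, the hypothesis on $\Sigma'$ holds for all fields with finitely many values. For such a field $a$,
\[
\Sigma'(a)=-\Phi(a)+H\big((a(g))_{g\ni o}\mid\kappa(o),(a(\bar g))_{g\ni o}\big)\le-\Phi(a)+\bar dH(a\mid\partial a).
\]
Apply this to $\xi_i$, where $\xi\le[\mu]$ takes finitely many values, and let $i\to\infty$. This gives
\begin{equation}\label{centre}
\Phi([\xi])\le\omega+\bar d\,H(\xi\mid\partial[\xi]).
\end{equation}
We shall find $\xi$ for which the last term is small and $\Phi([\xi])$ is nearly as large as $\Phi([\mu])$.

Write $a^0=[\mu]$ and fix $\gamma\in(0,1/2)$. Choose $y\le a^0$ with finitely many values so that $I(y;\bar y)\ge I(a^0;\bar a^0)-\gamma$. Let $k_0$ be the density of $(y,\bar y)$ with respect to the product of its marginals, and let $k=(1-\gamma)k_0+\gamma$. Let $P$ be the law of $(a^0,\bar a^0)$, and let $P'$ have density $k(y,\bar y)$ with respect to the product of the marginals of $P$. The relative entropy of $P$ with respect to $P'$ is at most $\gamma-\log(1-\gamma)\le3\gamma$.

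For $a\le a^0$, let $m_a$ be the conditional law of $y$ given $a$. Extending $k$ bilinearly, we have for $a,b\le a^0$
\begin{equation}\label{split}
I(a;\bar b)=D(a,b)+\E\log k(m_a,\bar m_b).
\end{equation}
Here $D(a,b)\in[0,3\gamma]$ is the relative entropy of the restrictions of $P$ and $P'$ to $(a,\bar b)$. It is increasing in both arguments.

Let $\eta$ be small. The implicit constants below do not depend on $\eta$. Given a closed field $a^j$, let $\xi^j$ be the cell containing $m_{a^j}$ in a cubical grid of mesh $\eta$. We translate the grid so that $m_{a^j}$ is within $\eta^{9/8}$ of the boundary of its cell with probability $O(\eta^{1/8})$. Put $b^j=[\xi^j]$ and $a^{j+1}=\partial b^j$. Then $a^{j+1}\le b^j\le a^j$, all three are closed, and $m_{a^j}-m_{b^j}=O(\eta)$.

Write $a=a^j$ and $b=b^j$, and substitute~\eqref{split} in
\[
I(a;\bar a\mid b,\bar b)=I(a;\bar a)-I(a;\bar b)-I(b;\bar a)+I(b;\bar b).
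\]
The terms $D$ contribute at most $D(a,a)-D(b,b)$. Since $k\ge\gamma$, the four logarithms sum to $\Lambda+O(\eta^3)$, where $\Lambda=O(\eta^2)$ is bilinear in $m_a-m_b$ and $\bar m_a-\bar m_b$, with coefficients depending on $(b,\bar b)$.

Suppose that, given $(b,\bar b)$, we drew $a$ and $\bar a$ independently from their laws given $b$ and given $\bar b$ respectively. Then $\Lambda$ would have mean zero. The true law has relative entropy $I(a;\bar a)-I(b;\bar b)$ with respect to this one. By Pinsker's inequality,
\[
I(a;\bar a\mid b,\bar b)\le D(a,a)-D(b,b)+O\Big(\eta^2\sqrt{I(a;\bar a)-I(b;\bar b)}+\eta^3\Big).
\]
Sum over $j<J=\lceil\eta^{-5/2}\rceil$. The differences telescope, so by Cauchy--Schwarz the sum is at most $3\gamma+O(\eta^{1/2})$. Hence, by~\eqref{mono}, $\Phi(b^j)\ge\Phi(a^0)-3\bar d\gamma/2-O(\eta^{1/2})$ for all $j<J$.

The $m_{a^j}$ form a reverse martingale, so $\E|m_{a^j}-m_{a^{j+1}}|^2\le\eta^{5/2}$ for some $j<J$. For this $j$, the field $a^{j+1}=\partial[\xi^j]$ predicts $\xi^j$ with error probability $O(\eta^{1/8})$. Fano's inequality gives $H(\xi^j\mid\partial[\xi^j])=O(\eta^{1/8}\log(1/\eta))$. Apply~\eqref{centre}, and let first $\eta$ and then $\gamma$ tend to zero.
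\end{proof}

\section{Structure of Nearly Regular Subgraphs}\label{sec:repair}

In this section we prove Theorem~\ref{repair}. Fix $c>c_0$ and $\gamma>0$. It is enough to find a $3$-regular subgraph at densities arbitrarily close to $c+\gamma$.

Let $\psi_c(x)=\pr({\rm Po}(cx)\ge2)$. If the vertices at depth $\ell$ in $\T_c$ are selected independently with probability $x$, then the iterate $\psi_c^\ell(x)$ is the probability that the root has a binary tree of depth $\ell$ with all its leaves selected. Since $c>c_3$, the function $\psi_c$ has exactly two positive fixed points. Iterates started below the smaller one tend to zero. Those started above it tend to the larger one, where the slope is less than one. The smaller fixed point decreases strictly with $c$.

Choose $q_0$ strictly between the smaller fixed points of $\psi_{c+\gamma}$ and $\psi_c$, and let $q$ be the larger fixed point of $\psi_{c+\gamma}$. Then
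\[
\lambda=\psi'_{c+\gamma}(q)=(c+\gamma)^2q\,e^{-(c+\gamma)q}<1 .
\]
We take $\eps,\theta>0$ small in terms of $c$ and $\gamma$, and then $\ell\ge2$ so large that
\begin{equation}\label{ell}
\psi_c^\ell(q_0)<\alpha/10,\qquad q-\eps<\psi_{c+\gamma}^\ell(q_0)\le\psi_{c+\gamma}^\ell(1)<q+\eps .
\end{equation}
Next we take $K$ large, and $\delta,x_0$ small, in terms of all of these and $\alpha$. In particular~\eqref{ell} should survive changes of order $\delta$ in the subscripts.

For integers $0\le t\le\delta n$, let $G_t$ be the following multigraph on $n+t$ vertices. Each ordered pair of vertices carries a Poisson number of red edges with mean $(c+t/n)/(2n)$, and a Poisson number of blue edges with mean $\gamma/(2n)$, all independently. We couple these so that $G_t\subseteq G_{t+1}$.

Fix an integer $0\le d\le x_0n$, called the {\it level}. A multiset $A$ of vertices of a coloured multigraph $\Gamma$ is {\it feasible} for $(\Gamma,t)$ if there are a set $F$ of edges and a multiset $S$ of at most $d$ vertices such that
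\[
\deg_F(v)+A(v)+S(v)\in\{0,3\}\quad\mbox{for all }v,
\qquad
|F_{\rm red}|-K|F_{\rm blue}|\ge\alpha n-t .
\]
We think of $A$ as half-edges to be supplied from outside. We call the elements of $S$ {\it defects}, and $F$ a {\it witness}. ``Feasible in $G_t-U$'' means feasible for $(G_t-U,t)$.

Feasibility is preserved when $\Gamma$ or $t$ increases. A change of $O(1)$ edges in $F$ can be paid for by increasing $t$ by $O(1)$. The second condition also ensures that a witness has at least $\alpha n/2$ edges, of which at most $3n/K$ are blue.

We use two simple properties of the process.

\begin{itemize}
\item[(P1)] Let $U$ be a set of $u$ vertices, found by exposing only edges of $G_s$ that meet $U$. Given what was exposed, $(G_t-U)_{t\ge s}$ is distributed as the process with its last $u$ vertices removed at each time. The latter lies between $G_{t-u}$ and $G_t$.

\item[(P2)] Let $|U|=O(1)$. In an interval of length $j$ after time $s$, except with probability $e^{-\Omega(j)}$, there arrive $\Omega(j)$ red edges with independent uniform ends in $G_s-U$. There also arrive $\Omega(j)$ vertices, each joined by red edges to three independent uniform vertices of $G_s-U$. These arrivals are independent of the past.
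\end{itemize}

Any tuple of at least two half-edges can be supplied by edges and at most one vertex of degree three. So (P2) provides $\Omega(j)$ independent uniform tuples of any fixed length at least two, each of which can be supplied. Let $A'$ be another such tuple. Since $p(1-p)^u\le1/u$, we have for any $A$, conditionally on the process before the interval,
\begin{equation}\label{supply}
\pr\big(A\cup A'\mbox{ is feasible in }G_s-U,\mbox{ but $A$ is not feasible after these arrivals}\big)=O(1/j).
\end{equation}

Now fix times $t_0<t_1\le\delta n$ with $t_1-t_0\le7\sqrt n$, and put
\[
\beta=\frac1n+\pr(\emptyset\mbox{ is feasible in $G_{t_1}$ but not in }G_{t_0}).
\]
Let $y$ be the first vertex. For times $s<t$ in $[t_0,t_1]$, both further than a large constant from the ends of this interval, define
\[
a(s,t)=\pr(\{y\}\mbox{ is feasible in $G_s$, and $\emptyset$ is not feasible in }G_t).
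\]
This increases with $s$ and decreases with $t$. We always write $j=t-s$, and assume that $n$ is large and that $j$ exceeds a suitable constant. Our aim is to show that $a(s,t)=O(\beta/j^2)$, uniformly in $d$, $t_0$ and $t_1$. The first lemma passes from $y$ to a neighbour.

\begin{lemma}\label{pass}
We have $a(s,t)=O(\beta)$. Moreover, apart from an event of probability $O(\beta/j^2)$, the following holds. If $\{y\}$ is feasible in $G_s$ and $\emptyset$ is not feasible in $G_t$, then $y$ has distinct neighbours $z,z'$ in $G_s$ such that both $\{z\}$ and $\{z,z'\}$ are feasible in $G_{s+\theta j}-y$.
\end{lemma}

\begin{proof}
With probability bounded away from zero, a uniformly random red edge arrives in any given unit of time. So by (P1), if $|U|=O(1)$ and $e$ is a uniformly random pair of vertices, then
\begin{equation}\label{pair}
\pr(e\mbox{ is feasible in $G_s-U$ but $\emptyset$ is not})=O(\beta).
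\end{equation}

Let $F$ be a witness for $\{y\}$ in $G_s$, and suppose that $\emptyset$ is not feasible in $G_t$. There is no defect or loop of $F$ at $y$. Otherwise, deleting $y$, and moving a defect to its neighbour if necessary, would make $\emptyset$ feasible. So $F$ has edges $yz$ and $yz'$, and $\{z,z'\}$ is feasible in $G_{s+2}-y$. The probability that $y$ lies in a double edge is $O(1/n)$, and the expected number of pairs of neighbours of $y$ is bounded. Hence~\eqref{pair} gives $a(s,t)=O(\beta)$.

Suppose that $z=z'$. The third half-edge at $z$ is not a defect, since $\emptyset$ is not feasible. So it leads to a vertex $u$ for which $\{u\}$ is feasible in $G_{s+3}-\{y,z\}$. By (P1) and the bound just proved, this case has probability $O(\beta/n)=O(\beta/j^2)$.

Now let $z\ne z'$. If $F$ has a defect or a loop at one of them, we delete that vertex as we did $y$. The other is then feasible alone, as required. If not, and $zz'\in F$, then deleting the triangle leaves a feasible pair. By~\eqref{pair}, this case also has probability $O(\beta/n)$.

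In the remaining case let $U=\{y,z,z'\}$. The other edges of $F$ at $z$ and at $z'$ end in two pairs $e$ and $e'$ of vertices outside $U$, and $e\cup e'$ is feasible in $\Gamma=G_{s+6}-U$. If $e$ or $e'$ is feasible in $G_{s+\theta j/2}-U$, then so is $\{z\}$ or $\{z'\}$ in $G_{s+\theta j}-y$. The expected number of choices for the six edges is bounded. So it remains to bound the probability, for independent uniform pairs $e,e'$ in $\Gamma$, that $e\cup e'$ is feasible in $\Gamma$ while none of $e$, $e'$, $\emptyset$ is feasible in $G_{s+\theta j/2}-U$.

Let $w_1,\dots,w_u$ be $u=\Omega(j)$ of the red edges given by (P2) between these two times. The event that there are too few contributes $e^{-\Omega(j)}O(\beta)$. Consider those subcollections of $e,e',w_1,\dots,w_u$ whose union is feasible in $\Gamma$. The $w_i$ are available as edges later, so on our event each such subcollection contains both $e$ and $e'$. Thus $\{e,e'\}$ is the unique minimal one. The $u+2$ pairs are exchangeable, so this has probability at most
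\[
\binom{u+2}{2}^{-1}\pr(\mbox{some subcollection is feasible in $\Gamma$, but $\emptyset$ is not}).
\]
The last probability is $O(\beta)$, since, if $u$ is a small enough multiple of $j$, at least $u+2$ red edges arrive before time $t$ with probability bounded away from zero.
\end{proof}

The next lemma says that the half-edges which can be added to a feasible set $\{y\}$ are essentially those one would expect from the $3$-core. The blue edges are needed for this.

\begin{lemma}\label{avail}
There is a time $s'\in[s,s+\theta j]$ with the following property. Let $\LL$ be the set of vertices of $G_{s'}$ that are roots of a binary tree of depth $\ell$ in the universal cover, and let $b,b'$ be uniformly random vertices. Then the probability that $\{y\}$ is feasible in $G_{s'}$, that $\emptyset$ is not feasible in $G_t$, and that either
\begin{itemize}
\item[\rm(i)] $b\notin\LL$ and $\{y,b\}$ is feasible in $G_{s'}$, or
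\item[\rm(ii)] $b,b'\in\LL$ and $\{y,b,b'\}$ is not feasible in $G_t$,
\end{itemize}
is at most $15\eps a^*+n^{-2}$, where $a^*=a(s+\theta j,t-2\theta j)$. The same bound holds for the process with one other vertex deleted.
\end{lemma}

\begin{proof}
Put $m=2^{\ell+1}$ and $\eta=\eps q_0^m/m$. We shall choose a large constant $N$, then $B=B_1N$ with $B_1$ large but independent of $N$, and then a much larger constant $N'$. By monotonicity we can choose $s'$ so that
\begin{equation}\label{sprime}
a(s',t-B-1)-a(s'-B-1,t-B-1)=O(a^*/j).
\end{equation}
Deleting one other vertex only adds one to the number $u$ in (P1), so we do not mention it again. Call an event {\it negligible} if its intersection with the event in the lemma has probability at most $\eps a^*$.

\step{Step 1} {\it Removing some random trees.}
Fix a witness $F$ for $\{y\}$ in $G_{s'}$, and then choose $b,b'$ and $N$ further uniformly random vertices, the {\it test roots}. Let $U$ be the set of vertices within distance $\ell-1$ of these $N+2$ roots. Call the edges leaving $U$ {\it boundary edges}.

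Except with probability $n^{-2}$, the empirical law of the neighbourhoods in $G_{s'}$ is close to its Poisson limit, by the usual concentration inequalities. So, apart from this and a negligible event, $U$ avoids $y$, induces $N+2$ disjoint trees, and has at most $B$ vertices and boundary edges in all.

Call a vertex {\it clean} if every vertex within distance $\ell$ of it in $F$ has three red edges in $F$. By the choice of $K$, $\delta$ and $x_0$, a fraction at least $\alpha/4$ of all vertices are clean. So, for large $N$, it is negligible that fewer than $\alpha N/5$ test roots are clean.

It is also negligible that $\{y\}$ is not feasible in $\Gamma=G_{s'}-U$. To see this, delete the vertices of $U$ one at a time, in the order of exploration. At each stage the next vertex is independent of the graph that remains. By (P1), the probability that this deletion is the one which destroys feasibility, while $\emptyset$ is not feasible in $G_t$, is at most the left side of~\eqref{sprime}. There are at most $B$ stages.

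We may therefore assume the event $\Pi$ that $\{y\}$ is feasible in $\Gamma$ and $\emptyset$ is not feasible in $G_{t-\theta j}-U$. Condition on $U$ and on the {\it shapes} of the trees, which include their colours and boundary edges but not the outer ends of those edges. By (P1), $\Pi$ has conditional probability at most $a^*$. The outer ends are independent uniform vertices of $\Gamma$, and are independent of the process outside $U$. The law of the shapes is within $o(1)$ of that of independent Poisson trees. So an event is negligible if, given the shapes and $\Pi$, its probability has a bound whose average over the shapes is less than $\eps$.

We generate the outer ends as follows. Take a list of $N'$ independent uniform vertices of $\Gamma$, and give the boundary edges distinct random places in the list. Apart from a negligible event, these places may be treated as independent.

\step{Step 2} {\it A hereditary family.}
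Let $\K$ be the family of sets $X$ of places in the list for which there is a set $X'$ of at least two other places such that $\{y\}\cup X\cup X'$ is feasible for $(\Gamma,s'+2B)$. Subsets of members of $\K$ belong to $\K$. Apply~\eqref{supply} to each of the boundedly many pairs $X,X'$, using the interval from $t-\theta j$ to $t-\theta j/2$, whose arrivals are independent of $\Pi$. Apart from a negligible event,
\begin{equation}\label{hered}
\{y\}\cup X\mbox{ is feasible in }G_{t-\theta j/2}-U\quad\mbox{for all }X\in\K,
\end{equation}
and the same statement holds at level $d-1$.

This disposes of (i). If $b\notin\LL$, a witness for $\{y,b\}$ has a defect in $U$. Let $X'$ be the set of ends of its boundary edges. Then $\{y\}\cup X'$ is feasible for $(\Gamma,s'+2B)$ at level $d-1$. If $|X'|=1$, then the witness has at least two defects in $U$, since $U$ induces a forest and $\ell\ge2$. In that case we replace $X'$ by a defect. If $|X'|\ge2$, we use~\eqref{hered} at level $d-1$ with $X=\emptyset$. In all cases $\{y\}$ is feasible in $G_t$ at level $d-1$. Placing a defect at $y$ makes $\emptyset$ feasible in $G_t$, a contradiction.

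\step{Step 3} {\it Containers.}
For a set $W$ of places, let $p_i(W)$ be the proportion of $i$-tuples of places whose union with $W$ lies in $\K$. Let $p(W)=\sum_{i=0}^{m-1}p_i(W)$, and put
\[
\C(W)=\{x:\ p(W)-p(W\cup\{x\})\le\eta\}.
\]
Each $X\in\K$ has a subset $W$ of size at most $m/\eta$ with $X\subseteq\C(W)$. Indeed, start with $W=\emptyset$, and keep adding elements of $X$ that lie outside $\C(W)$. Each addition decreases $p(W)$ by more than $\eta$.

Also, if $W\in\K$, then at most $m\eta (N')^m$ tuples $(x_1,\dots,x_m)$ from $\C(W)$ fail to lie in $\K$. For such a tuple, consider the least $i$ with $W\cup\{x_1,\dots,x_i\}\notin\K$. Given $x_i\in\C(W)$, the proportion of choices of $x_1,\dots,x_{i-1}$ for which this happens is $p_{i-1}(W)-p_{i-1}(W\cup\{x_i\})\le\eta$.

The family $\K$ does not depend on the places given to the boundary edges. We consider two cases according to $\K$.

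\step{Case 1} {\it $|\C(W)|<q_0N'$ for all $W\in\K$.}
Take the places of the boundary edges of $F$, and omit those in the tree of one clean test root. This gives a member of $\K$. So there is a set $W\in\K$, consisting of the places of at most $m/\eta$ boundary edges, such that at least $\alpha N/5-1$ test roots have a red binary tree of depth $\ell$ with all its leaves in $\C(W)$.

There are at most $(B+1)^{m/\eta}$ choices for these boundary edges. Given their places, every other boundary edge falls in $\C(W)$ independently with probability less than $q_0$. Averaging over the shapes and using~\eqref{ell}, we obtain the bound
\[
(B_1N+1)^{m/\eta}\,\pr\big({\rm Bin}(N,\alpha/10)\ge\alpha N/5-1-m/\eta\big)+o(1).
\]
This is less than $\eps$ for large $N$, so Case 1 is negligible.

\step{Case 2} {\it $|\C(W)|\ge q_0N'$ for some $W\in\K$.}
Fix such a $W$ before choosing the places. By~\eqref{ell}, the probability that $b$ lies in $\LL$ but has no binary tree of depth $\ell$ with all its leaves in $\C(W)$ is at most $2\eps+o(1)$, on average over the shapes. The same holds for $b'$.

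If both trees exist, choose them knowing only which boundary edges fall in $\C(W)$. Their leaves form a uniform $m$-tuple from $\C(W)$. This lies in $\K$ except with probability $m\eta q_0^{-m}=\eps$. We may then add the two binary trees to the witness given by~\eqref{hered}. So $\{y,b,b'\}$ is feasible in $G_t$, and (ii) fails.

The excluded events have total probability at most $15\eps a^*+n^{-2}$.
\end{proof}

\begin{lemma}\label{rare}
We have $a(s,t)=O(\beta/j^2)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{pass}. Then apply Lemma~\ref{avail} to the process with $y$ deleted, with the times $s+\theta j$ and $t-3K$, and with a neighbour $z$ of $y$ as the distinguished vertex. This gives a time $s'$ and a set $\LL$ in $G_{s'}-y$. Put $a'=a(s+2\theta j,t-3\theta j)$.

Suppose that $\emptyset$ is not feasible in $G_t$, and that $y$ has neighbours $z,z'$ for which $\{z\}$ and $\{z,z'\}$ are feasible in $G_{s'}-y$. Consider the edges of $G_{s'}$ at $y$ other than $yz$. If none of them leads to $\LL$, then (i) holds with $b=z'$. If two of them lead to vertices $b,b'\in\LL$, then (ii) holds, because otherwise adding $y$ and three edges would make $\emptyset$ feasible in $G_t$. The only other possibility is that exactly one of them leads to $\LL$.

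The edges at $y$ form a Poisson process independent of the rest of the graph. Their mean number is $c+\gamma+O(\delta)$. Except with probability $n^{-2}$, the set $\LL$ has density within $2\eps$ of $q$. By (P1), the expected number of edges $yz$ giving the last possibility is at most
\[
\big((c+\gamma)\cdot(c+\gamma)q\,e^{-(c+\gamma)q}+C_1\eps\big)a'+O(n^{-2})=(\lambda+C_1\eps)a'+O(n^{-2}).
\]
By Lemma~\ref{avail}, the other two possibilities contribute at most $C_1\eps a'+O(n^{-2})$. Here $C_1$ depends only on $c$ and $\gamma$. Since $n^{-2}=O(\beta/j^2)$, we obtain
\[
a(s,t)\le(\lambda+2C_1\eps)\,a(s+2\theta j,\,t-3\theta j)+O(\beta/j^2).
\]
We chose $\eps$ and $\theta$ small, so $(\lambda+2C_1\eps)(1-6\theta)^{-2}<1$. The lemma follows by induction on $j$, starting from the bound $a(s,t)=O(\beta)$ for bounded $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{repair}]
Let $D_t$ be the least level at which $\emptyset$ is feasible in $G_t$. It is nonincreasing in $t$. If $D_s=D_t=d+1$, then a witness at time $s$ has defects at $(d+1)/3$ or more vertices. Each of these vertices is feasible in $G_s$ at level $d$, whereas $\emptyset$ is not feasible in $G_t$ at that level. By symmetry and Lemma~\ref{rare},
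\begin{equation}\label{level}
(d+1)\,\pr(D_s=D_t=d+1)=O\Big(\frac{n\,\pr(D_{t_1}\le d<D_{t_0})+1}{j^2}\Big).
\end{equation}

Let $1/n\le x\le x_0$, put $j=\lceil x^{-1/2}\rceil$, and consider a time interval $[T,T']$ of length $x^{1/8}n$. It contains $\Omega(x^{5/8}n)$ consecutive intervals $[t_0,t_1]$ of length $3j$. Each level is crossed at most once, so one of these intervals satisfies
\[
\sum_{d<xn}\pr(D_{t_1}\le d<D_{t_0})=O(x^{3/8}).
\]
Let $[s,t]$ be its middle third. Then $\pr(D_t<D_s\le xn)=O(x^{3/8})$, and summing~\eqref{level} gives
\[
\pr(x^{9/8}n<D_s=D_t\le xn)=O\big(x^{-9/8}\cdot x^{3/8}\cdot x\big)=O(x^{1/4}).
\]
Therefore
\[
\pr(D_{T'}>x^{9/8}n)\le\pr(D_T>xn)+O(x^{1/4}).
\]

The red edges of $G_0$ contain a copy of $\G(n,c_0/n)$. So for any fixed $x\in(0,x_0]$, a.a.s.\ $D_0\le xn$. Apply the last inequality with $x,x^{9/8},x^{81/64},\dots$ until the parameter falls below $1/n$. If $x$ is small, the total time used is less than $\delta n$, and the errors sum to $O(x^{1/4})$. As $x$ is arbitrary, a.a.s.\ $D_{\delta n}=0$. That is, $G_{\delta n}$ has a nonempty $3$-regular subgraph.

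The multigraph $G_{\delta n}$ is simple with probability bounded away from zero. Conditioned on this, it is $\G(n',p)$ with $n'=n+\delta n$ and $pn'\le(1+\delta)(c+\gamma+\delta)$. Since $c-c_0$, $\gamma$ and $\delta$ can be taken arbitrarily small, the theorem follows by monotonicity.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

Number the half-edges of $\G(n,c/n)$ at random, and let $G^\Delta$ be its truncation at $\Delta$. Given its degree sequence, $G^\Delta$ is a uniformly random simple graph with those degrees. Its empirical degree law converges in probability to that of the truncated tree. A configuration multigraph with bounded degrees is simple with probability bounded away from zero. So Lemmas~\ref{realise} and~\ref{first} apply to $G^\Delta$.

\step{Case 1} $c<\rho$.

Suppose that, along some sequence of $n$, there is a $3$-regular subgraph with probability bounded away from zero. A standard first moment calculation gives $\alpha>0$ such that a.a.s.\ no set of $s\le\alpha n$ vertices spans $3s/2$ or more edges. So we can choose a sequence of outcomes with the following properties. They converge locally to $\T_c$. They have $3$-regular subgraphs on at least $\alpha n$ vertices. For each fixed $\Delta$, set of symbols and $\gamma$, the conclusion of Lemma~\ref{first} eventually holds for $G^\Delta$.

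Along a subsequence, these subgraphs converge locally to an invariant subgraph of $\T_c$ with degrees in $\{0,3\}$, which contains the root with probability at least $\alpha$. Given $t$, we can mark the edges of the finite graphs so that the marks converge jointly to independent marks of density $t$. Any local decoration of a truncation of the limit can then be applied to $G^\Delta$. Its empirical law converges, so $\Sigma\ge0$. Thus the limit is an admissible $3$-regular subgraph of $\T_c$, contrary to the definition of $\rho$.

This argument and~\eqref{known} also show that $\rho$ is finite.

\step{Case 2} $c>\rho$.

Choose $c_0<c$ such that $\T_{c_0}$ has an admissible $3$-regular subgraph, and let $\alpha>0$ be the probability that it contains the root. Then $\psi_{c_0}^\ell(1)\ge\alpha$ for all $\ell$, so $c_0\ge c_3$.

Let $x>0$. For large $\Delta$, truncation changes the degree of the root in the subgraph with probability less than $\min(x,\alpha)/10$. Apply Lemma~\ref{realise} to the truncated tree, with $r=1$ and a small error. In the resulting labelling of $G^\Delta$, keep the edges that are selected at both ends. We obtain a.a.s.\ a subgraph of $\G(n,c_0/n)$ of maximum degree at most three, with at least $\alpha n$ edges and deficiency at most $xn$. By Theorem~\ref{repair}, $\G(n,c/n)$ a.a.s.\ has a $3$-regular subgraph. \qed

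\section{Proof of Lemma~\ref{realise}}\label{sec:lem}

We plant a labelling, and show that the planted graph is close to an ordinary one. If it were not, the posterior law of the labels would give a local decoration of $Y$ with negative entropy.

Let $G_n$ have $M$ edges. We regard it as a uniformly random arrangement $G=(e_1,\dots,e_M)$ of the half-edges in ordered pairs. Let $s_R(h)$ be the labelled tree of depth $R$ on the side of $v(h)$, as seen from $h$, including degrees and numbers of half-edges. Together with the vertex labels this is a local decoration of $Y$. Denote its types by $X_R$ and $x_R$, and its value of $\Sigma$ by $\Sigma_R$. By admissibility, $\Sigma_R\ge0$.

\step{The planted model.}
The conditions for balance are linear equations with integer coefficients. So we can choose balanced numbers of vertices of each type in the support of $X_R(o)$, which fit the degree sequence and whose proportions tend to the law of $X_R(o)$. The remaining $o(n)$ vertices are {\it spare}. Their half-edges receive a new type, which is its own reverse. By a diagonal argument, we can make these choices consistent under truncation of the types from any fixed $R'$ to $R<R'$, for large $n$.

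Let ${\cal S}_R$ be the set of pairs $(X,G)$, where $X$ is an assignment with these numbers and $G$ is compatible with $X$. The planted model is the uniform law on ${\cal S}_R$. As in Lemma~\ref{first},
\begin{equation}\label{count}
|{\cal S}_R|=(2M)!\,\exp(n\Sigma_R+o(n)).
\end{equation}
By induction on the depth, each vertex that is not spare has the type $X_R$ determined by $G$ and the vertex labels. So truncation embeds ${\cal S}_{R'}$ in ${\cal S}_R$. In particular $\Sigma_R$ decreases to a limit $\Sigma_\infty\ge0$.

Given $X$, the graph is a union of independent uniform matchings. It a.a.s.\ has $o(n)$ vertices on short cycles. By Azuma's inequality, as in~\cite[Theorem 2.19]{W}, a function that changes by at most $b$ when two edges are switched differs from its mean by $u$ with probability at most $2\exp(-u^2/(CMb^2))$, where $C$ is absolute. The same is true in the uniform model.

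Apply this to the proportion of vertices whose $X$-labelled ball of radius $L$ lies in a given set. Here $b=O(1/n)$, with a constant independent of $R$. On the image of ${\cal S}_{R+L}$ this proportion tends to its value in $Y$, and this image has probability $\exp(-n(\Sigma_R-\Sigma_{R+L})+o(n))$. It follows that
\begin{equation}\label{close}
\begin{minipage}{0.86\textwidth}
for fixed $L$, the empirical law of the $X$-labelled balls of radius $L$ is a.a.s.\ within $O(\sqrt{\Sigma_R-\Sigma_\infty})+o(1)$ of their law in $Y$, with a constant independent of $R$.
\end{minipage}
\end{equation}

Let $G_m=(e_1,\dots,e_m)$, and let $K_m$ be the relative entropy of its planted law with respect to its uniform law. We shall prove that for every $\eps_0>0$,
\begin{equation}\label{quiet}
\liminf_{R\to\infty}\ \limsup_{n\to\infty}\ K_{(1-\eps_0)M}/n=0 .
\end{equation}

This implies the lemma. Let $\Psi(G)$ be the least distance, over all labellings, between the two laws in the lemma. It changes by $O(1/n)$ under a switching, and $\Psi=o(1)$ in the planted model when $R\ge r$. Put $m=(1-\eps_0)M$. The support of the planted law of $G_m$ has uniform probability at least $e^{-K_m}$. Every completion of a member of this support has $\Psi=O(\eps_0)$. By concentration, $\Psi=O(\eps_0+\sqrt{K_m/n})$ a.a.s.\ in the uniform model. The constants do not depend on $R$ or $\eps_0$, so the lemma follows.

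Suppose that~\eqref{quiet} fails. Then there is $\beta>0$ such that, for all large $R$, we have $K_{(1-\eps_0)M}\ge\beta n$ along a sequence of $n$. Write $H_2$ for the binary entropy. Choose $\eps<\min(\eps_0/2,1/4)$ with $\bar dH_2(2\eps)<\beta/2$. Choose $\delta$ with $\delta+3\delta/\eps<\beta/8$, and a new depth $r$ with $\Sigma_r-\Sigma_\infty<\delta$.

For $R\ge r$, let $Z_v$ and $z_h$ be the planted types truncated to depth $r$. Let $H_Z=H(X_r(o)\mid\deg o)$ and $H_z=H(x_r(h))$, computed in $Y$. Finally choose $\eta$ so that, for laws on the possible values of $z_h$, a change of at most $\eta$ in each probability changes the entropy by at most $\beta/(8\bar d)$. None of these choices depends on $R$. In Steps 1--4, $R$ is fixed and $n\to\infty$.

\step{Step 1} {\it The observations.}
Choose a number uniformly from $\{0,\dots,\lfloor\sqrt n\rfloor\}$, and {\it pin} that many independent uniform vertices $v$, by revealing $v$ and $Z_v$. Let $O_j$ consist of $G_j$, the pins, and an independent uniformly random translate of the grid of mesh $\eta$. For random vertices $u,v$, the decrease in $H(Z_v\mid O_j,v)$ caused by one more pin is $I(Z_u;Z_v\mid O_j,u,v)$. These decreases telescope, so
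\begin{equation}\label{pin}
\frac1{n^2}\sum_{u,v}I(Z_u;Z_v\mid O_j)=o(1).
\end{equation}

Half-edges in $G_j$ are {\it revealed}, and the other $N_j=2(M-j)$ are {\it free}. Put
\[
k_j=\log\big(N_{j-1}(N_{j-1}-1)\big)-H(e_j\mid O_{j-1}),
\]
and define $k_j^Z\ge k_j$ in the same way, conditioning also on $Z$. The first half of $e_j$ is a uniform free half-edge, and the second half has the reversed type. Hence $k_j^Z\ge H_z-o(1)$ uniformly for $j\le M-\sqrt M$. Since $(Z,G)$ determines $X$, equation~\eqref{count} gives
\[
\sum_{j\le M}k_j^Z=H(Z)-n\Sigma_R+o(n)\le MH_z+\delta n+o(n).
\]

For a free half-edge $h$, let $\pi(h;G_j)$ be the conditional law of $z_h$ given $O_j$. It does not depend on the order or orientation of the edges. Let $h^*$ be the first half of $e_M$. Given $O_j$, it is a uniform free half-edge independent of $Z$. So $\pi(h^*;G_j)$ is a martingale for $j<M$, and the numbers
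\[
\iota_j=\E|\pi(h^*;G_j)-\pi(h^*;G_{j-1})|^2
\]
have sum at most one. By Markov's inequality, there is $m$ between $(1-2\eps)M$ and $(1-\eps)M$ such that
\begin{equation}\label{choice}
k_m^Z\le H_z+\frac{3\delta n}{\eps M}+o(1),\qquad \iota_{m-i}\le\frac{6\cdot2^i}{\eps M}\quad(0\le i<m).
\end{equation}
Note that $K_m\ge\beta n$. By exchangeability of the edges, for a uniform free half-edge $h$,
\begin{equation}\label{infl}
\E\sum_{e\in G_j}|\pi(h;G_j)-\pi(h;G_j-e)|^2=j\iota_j .
\end{equation}

For a revealed half-edge $h$ of $G_m$, lying in the edge $e$, define the {\it message} $\pi_h=\pi(h;G_m-e)$. Let $\mu(h)$ be the index of the grid cell containing $\pi_h$. Let $\kappa(v)$ record the degree of $v$ in $G_n$ and which of its half-edges are revealed. Both labels are determined by $O_m$. We use the notation of Lemma~\ref{descent} for the empirical laws of $(G_m,\kappa,\mu)$. This graph has mean degree $2m/n$.

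\step{Step 2} {\it We claim that}
\begin{equation}\label{bethe}
\E S(\mu)-\frac mn\,k_m\ge\frac{3\beta}{4}-o(1).
\end{equation}
By the chain rule, $K_m=\sum_{j\le m}k_j^Z-H(Z)+H(Z\mid G_m)$. The pins carry information $o(n)$, so
\begin{equation}\label{e1}
K_m\le mH_z+\delta n-nH_Z+H(Z\mid O_m)+o(n).
\end{equation}
In particular $K_m=O(n)$. Let $e_m=(h,\bar h)$. We bound $H(Z\mid O_m)$ by means of three inequalities.

The first is
\begin{equation}\label{e2}
H(Z\mid O_m)\le\sum_vH(Z_v\mid O_m)-mH(z_h\mid O_m)+o(n).
\end{equation}
Take $\ell$ independent samples $Z^1,\dots,Z^\ell$ from the law of $Z$ given $O_m$. Let $\nu$ be the empirical law of their joint types on vertices, and $\nu'$ that on revealed half-edges. Choose the set of revealed half-edges, then the types, and then a compatible pairing. As in Lemma~\ref{first}, the number of possibilities for $(G_m,Z^1,\dots,Z^\ell)$ with given $\nu,\nu'$ is at most $(2m)!\exp(nH(\nu)-mH(\nu')+O(n))$. For large $n$, the last constant does not depend on $\ell$. The entropy of this object is at least $\log(2m)!-K_m+\ell H(Z\mid O_m)$. Hence
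\[
\ell H(Z\mid O_m)\le\E\big(nH(\nu)-mH(\nu')\big)+O(n).
\]
By~\eqref{pin} and Chebyshev's inequality, $\nu$ and $\nu'$ are within $o(1)$ in probability of their conditional means given $O_m$. These means are mixtures of $\ell$-fold product measures. The entropy of such a mixture is $\ell$ times the average entropy of a factor, up to an error $O(\log\ell)$, since the frequencies of the symbols form a sufficient statistic. Dividing by $\ell$ and letting $\ell\to\infty$ proves~\eqref{e2}.

For the second, put $H^*=H(z_h\mid O_{m-1},h)$. Expanding $H(e_m,z_h\mid O_{m-1})$ in two ways gives
\[
k_m-H(z_h\mid O_m)=k_m^Z-I(Z;e_m,z_h\mid O_{m-1}).
\]
Knowledge of $e_m$ and $z_h$ fixes both $z_h$ and $z_{\bar h}$. So the mutual information is at least $-\E\log p$, where $p$ is the probability, given only $O_{m-1}$, that these two half-edges have the types they actually have.

By~\eqref{pin}, the types of a uniform pair of free half-edges are nearly independent given $O_{m-1}$. Since $k_m$ is bounded, the same holds in probability for the pair $e_m$. Thus
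\[
p=\pi(h;G_{m-1})(z_h)\,\pi(\bar h;G_{m-1})(z_{\bar h})+o(1)
\]
in probability. Each factor is at most $u$ with probability $O(u)$, so its logarithm is uniformly integrable, with mean $-H^*$. We conclude that
\begin{equation}\label{e3}
-H(z_h\mid O_m)\le k_m^Z-k_m-2H^*+o(1).
\end{equation}

For the third, let $v$ be a uniform vertex, and let $A$ be the list of the $\mu(\bar g)$ over the revealed half-edges $g$ at $v$. Let $g$ now denote a uniform revealed half-edge. Then
\begin{align*}
\frac1n\sum_uH(Z_u\mid O_m)&\le H(Z_v\mid O_m,\kappa(v),A)\\
&\le H(Z_v\mid\deg v)+H(A\mid O_m,\kappa(v),Z_v)-H(A\mid O_m,\kappa(v))\\
&\le H_Z+\E S(\mu)-\frac{2m}{n}I(\mu(g);z_g\mid O_m)+o(1).
\end{align*}
The last line uses subadditivity over the entries of $A$. The empirical law of the revealed types converges, so $H(z_g\mid O_m)\ge H_z-o(1)$. By exchangeability and the choice of $\eta$, we have $H(z_g\mid O_m,\mu(g))\le H^*+\beta/(8\bar d)$. Therefore
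\begin{equation}\label{e4}
\frac1n\sum_uH(Z_u\mid O_m)\le H_Z+\E S(\mu)-\frac{2m}{n}(H_z-H^*)+\frac\beta8+o(1).
\end{equation}
Combining \eqref{choice} and \eqref{e1}--\eqref{e4} gives
\[
\beta\le\delta+3\delta/\eps+\beta/8+\E S(\mu)-(m/n)k_m+o(1),
\]
which proves~\eqref{bethe}.

\step{Step 3} {\it For each fixed $i$, we claim that}
\begin{equation}\label{info}
\E\,I(\mu_i;\bar\mu_i)\le k_m+o(1).
\end{equation}
Fix $J$. For a free half-edge $h$ of $G_{m-J}$, define $\mu_i'(h)$ like $\mu_i(h)$, but compute all messages in $G_{m-J}$, counting $h$ as revealed in $\kappa(v(h))$. We first show that a.a.s.\ $\mu_i'=\mu_i$ on the last $J$ edges of $G_m$.

These edges are a.a.s.\ far from each other and from short cycles. Since the grid is random, it is enough to show that the relevant messages change by $o(1)$ in probability. Let $h$ belong to $e_m$. For the message at $h$ this follows from~\eqref{choice}. The others belong to half-edges $g$ within bounded distance of $h$, with $h$ on the side of $\bar g$. We remove first $e_m$ and then the other $J-1$ edges.

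For the first removal, exchangeability lets us take $g$ in $e_m$ instead, and bound the effect on $\pi(g;G_{m-1})$ of removing an edge near $\bar g$. Given $X$, $G_{m-1}$ and $g$, the half-edge $\bar g$ is uniform among the free ones of a prescribed type. Unless $g$ is spare, there are a.a.s.\ $\Omega(n)$ of these. So each edge is near $\bar g$ with probability $O(1/n)$, and the effect is $o(1)$ by~\eqref{choice} and~\eqref{infl}. For the other removals, $h$ is a uniform free half-edge of $G_{m-1}$. So each $g$ is near $h$ with probability $O(1/n)$. By~\eqref{choice}, removing $J-1$ random edges changes the message at a uniform $g$ by $o(1)$, and the assertion follows.

Let $\hat I$ be the mutual information of the empirical law of the $J$ pairs $(\mu_i'(h),\mu_i'(\bar h))$ on the last $J$ edges. Suppose these edges were chosen uniformly, given $O_{m-J}$. Then the $2J$ values would be independent and identically distributed, up to a factor $1+o(1)$ in the probabilities. A given empirical law would have probability at most $(1+o(1))e^{-J\hat I}$, and so $\E e^{J\hat I}\le J^{O(1)}$.

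The true conditional law of these edges has mean relative entropy $k_{m-J+1}+\dots+k_m$ with respect to the uniform one. By exchangeability this is at most $Jk_m+o(1)$. The variational formula for relative entropy gives $J\,\E\hat I\le Jk_m+O(\log J)$. Finally, the last $J$ edges are a uniform sample from $G_m$. Letting $J\to\infty$ proves~\eqref{info}.

\step{Step 4} {\it The messages are local.}
Let $\tau(h)$ be the tree of depth $L$ in $G_m$ on the side of $v(h)$, labelled by $X$ and $\kappa$. Let $f(\tau)$ be the average of $\pi_h$ over the revealed $h$ with $\tau(h)=\tau$. We claim that, for a uniform revealed $h$,
\begin{equation}\label{local}
\E|\pi_h-f(\tau(h))|^2\le\frac{96}{\eps L}+o(1).
\end{equation}
The important point is that this bound does not depend on $R$.

By concentration, we may pass to a subsequence on which the frequency of each $\tau$ tends in probability to a constant $p(\tau)$. Consider the first halves of $e_{m-1}$ and $e_m$, and remove both edges. By~\eqref{choice}, the left side of~\eqref{local} is
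\begin{equation}\label{var}
\sum_{\tau:\,p(\tau)>0}\frac1{2p(\tau)}\E\Big[|\pi(h;\Gamma)-\pi(g;\Gamma)|^2\,;\ \tau(h)=\tau(g)=\tau\Big]+o(1).
\end{equation}
Here $\Gamma=G_{m-2}$, and $h,g$ are independent uniform free half-edges, each counted as revealed in its own $\tau$. We may assume that the balls of radius $L$ around them are disjoint induced trees, with no pins and no edges between them.

Let $b_1,\dots,b_l$ be the edges of $\Gamma$ leaving the first ball, and let $b'_1,\dots,b'_l$ be the corresponding edges for the second. Exchanging the inner ends of $b_i$ and $b_i'$ preserves compatibility with $X$. So these $l$ switchings generate a cube of equally likely graphs. Performing all of them has the same effect as exchanging the two balls. By the symmetry of the model, it turns $\pi(h;\Gamma)$ into $\pi(g;\Gamma)$.

For any vector-valued function on a cube, the mean squared difference across a long diagonal is at most the sum, over the directions, of the mean squared differences along edges. This is Enflo's inequality~\cite{E}, and it is immediate from the Fourier expansion. The two graphs related by the $i$th switching have the common subgraph $\Gamma-b_i-b_i'$. So, inside the expectation in~\eqref{var}, we may replace the squared difference by
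\[
8\sum_i|\pi(h;\Gamma)-\pi(h;\Gamma-b_i)|^2+8\sum_i|\pi(h;\Gamma-b_i)-\pi(h;\Gamma-b_i-b_i')|^2 .
\]

The second sum has mean $o(1)$. Indeed, a given edge is near $g$ with probability $O(1/n)$, and $e_{m-2}$ is near $h$ with probability $O(1/n)$ given $O_{m-3}$ and $h$. By exchangeability, the mean is $O(n^{-2}m^2\iota_{m-3})=o(1)$.

In the first sum, averaging over $g$ cancels the factor $1/p(\tau)$. So~\eqref{var} is at most $4\chi_L+o(1)$, where $\chi_L$ is the part of the sum~\eqref{infl}, for $j=m-2$, that comes from edges joining distances $L$ and $L+1$ from $v(h)$. By~\eqref{choice}, $\sum_L\chi_L\le24/\eps$. The left side of~\eqref{local} does not increase with $L$, so using the best radius up to $L$ proves the claim.

\step{Step 5} {\it The contradiction.}
For each large $i$, put $L=i^2$. Take $R$ so large that the bound in~\eqref{close} is less than $1/i$ at radius $L+i+2$, and then take $n$ large. Since $S(\mu)$ is bounded independently of $i$, it follows from~\eqref{bethe} and~\eqref{info} that
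\begin{equation}\label{witness}
S(\mu)-\frac mn\,I(\mu_i;\bar\mu_i)\ge\frac\beta2
\end{equation}
with probability bounded away from zero, uniformly in $i$.

By~\eqref{local} and Markov's inequality, we can fix an outcome satisfying~\eqref{witness} in which $\mu(h)$ is the cell of $f(\tau(h))$ for all but a fraction $O(1/i)$ of the revealed half-edges. The revealed edges form a uniform $m$-subset of the edges. So we can also require that the $X$-labelled balls of radius $L+i+2$, with the revealed edges marked, have a law within $2/i$ of their law in $Y$ with independent marks of density $t=m/M$.

Let $i\to\infty$, and take a subsequential local limit of these outcomes $(G_m,\kappa,\mu)$. The set of symbols is fixed, so the limit is a tree of the kind considered in Lemma~\ref{descent}. By~\eqref{witness} and monotonicity, it satisfies
\[
I([\mu];\overline{[\mu]})<\infty,\qquad\Phi([\mu])\ge\beta/2 .
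\]

On the other hand, let $a$ be a field on this limit with finitely many values and bounded radius. In $Y$ with marks of density $t$, label each marked half-edge with the cell of $f(\tau(h))$, using the function $f$ and the grid of the $i$th outcome. Apply $a$ to the marked subgraph, and give the unmarked half-edges a blank symbol. This is a local decoration $\xi$ of $Y$. Separating the entropy of the marks, we find
\[
0\le\Sigma(\xi)=\frac{\bar d}{2}H_2(t)+\Sigma'(a),
\]
where $\Sigma'(a)$ is computed on the marked subgraph. As $i\to\infty$, this value of $\Sigma'(a)$ tends to its value on the limit tree. Since $t\ge1-2\eps$, the limit satisfies $\Sigma'(a)\ge-\beta/4$ for all such $a$. Lemma~\ref{descent} gives $\Phi([\mu])\le\beta/4$, a contradiction. This proves~\eqref{quiet}, and with it Lemma~\ref{realise}. \qed

\end{document}
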